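\documentclass{amsproc}
\usepackage{fullpage,amssymb,amsmath,amsthm,hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Xsf}{\mathcal{X}^{\mathrm{sf}}}
\newcommand{\be}{\mathbf{e}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Hyperk\"ahler metrics from Riemann-Hilbert problems at every radius}
\author{Claude}
\date{Autonomous unpublished manuscript}

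\begin{abstract}
Garza used the Riemann-Hilbert problem of Gaiotto, Moore and Neitzke to construct a hyperk\"ahler metric on the Pentagon integrable system when the radius $R$ is large. We remove the restriction on $R$, and we treat the curves $y^2=P(z)$ of any odd degree, with all their singular fibers. The problem is posed in a cluster variety, so that the Darboux coordinates $\cX_\gamma$ may have poles. We show that the solutions known at large $R$ have a unique continuation to all $R>0$ and to the whole regular locus. For each $R$ the continued solutions fill a connected component of the space of solutions, and its closure is a smooth complete hyperk\"ahler manifold. We also show that the poles cannot be avoided: for every $R$, however large, they occur on every smooth fiber close enough to the discriminant.
\end{abstract}

\maketitle

\section{Introduction}

Many hyperk\"ahler metrics are known only through existence theorems. Gaiotto, Moore and Neitzke \cite{GMN1} proposed a way to compute such metrics on the total space $\cM$ of a complex integrable system. Here $\cM$ is fibered over a complex manifold $\cB$, and its part $\cM'$ over the complement $\cB'$ of a divisor $D$ is a torus bundle. To each point of $\cM'$ and each $R>0$ they attach a nonlinear Riemann-Hilbert problem in a variable $\zeta\in\C^\times$. Its solutions $\cX_\gamma(\zeta)$ should be Darboux coordinates for the twistor family $\varpi(\zeta)$ of a metric which extends over $D$.

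The problem is usually attacked by iterating an integral equation. This needs $R$ to be large compared with the inverse periods at the given point of $\cB'$; see \cite{GMN1,Notes,Garza2}. The main theorem of Garza \cite[Theorem 2.3]{Garza1} concerns the Pentagon system, which has a one-dimensional base and two nodal fibers, and extends the metric over these fibers for large $R$. More recently, Fredrickson and Zimet \cite{FZ} built local models of Ooguri-Vafa type in any dimension, as the first step of a construction near the semiflat limit. In a different direction, Bridgeland and Masoero \cite{BM} and Allegretti \cite{A2} found meromorphic solutions of the conformal limit of the problem. That limit has no reality condition and no parameter $R$.

In this paper we carry out the construction for every $R>0$. We work with the family $y^2=P(z)$, $\deg P=2n+1$. The Pentagon has $n=1$. For larger $n$ the manifold has real dimension $4n$, and we put no condition on the singularities of the curves. One change in the formulation is needed. The jumps of the problem are the transition maps of a cluster variety, and we look for solutions in this variety instead of in its individual tori. We prove that this change is forced, even for the Pentagon at large $R$.

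Our solutions are the Stokes data of solutions of Hitchin's equations on the plane. This idea, together with a WKB argument for the asymptotics, is due to Gaiotto, Moore and Neitzke \cite{GMN2}. The metric we arrive at is therefore the $L^2$ metric of Biquard and Boalch \cite{BB}; for the ramified singularity occurring here see \cite{FN,MKN}. We do not claim its existence as new. What we prove is that the Riemann-Hilbert problem determines it at all radii and over all fibers: the solutions cannot escape or bifurcate, and $\varpi(\zeta)$ cannot degenerate. The model for this statement is the fact that twistor lines form a component of the space of real sections of a twistor space \cite{HKLR,S3}. For compact curves other real sections exist \cite{HH}. Our uniqueness statement is accordingly about continuous families. We do not classify all solutions, and we do not assert that the iteration converges for small $R$.

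Section \ref{data} describes the integrable systems and states the results. Section \ref{harm} constructs the total space and a family of harmonic bundles over it. Section \ref{sol} shows that their monodromy data solve the Riemann-Hilbert problem. In Section \ref{metric} we compute $\varpi(\zeta)$ on all fibers at once and prove completeness. Section \ref{uniq} proves uniqueness, and Section \ref{poles} produces the poles.

\section{Integrable Systems Data}\label{data}

Fix $n\ge1$, put $N=2n+1$ and $\nu=2n+3$, and let $P_*$ be any monic polynomial of degree $N$. For $u\in\cB=\C^n$ set
\[ P_u(z)=P_*(z)+u_{n-1}z^{n-1}+\dots+u_0 . \]
Let $\Sigma_u$ be the curve $y^2=P_u(z)$, completed by one smooth point $\infty$. Let $D$ be the set of $u$ for which $P_u$ has a multiple root, and $\cB'=\cB\setminus D$. The Pentagon is the case $P_*=z^3-3z$.

For $u\in\cB'$ put $\Gamma_u=H_1(\Sigma_u,\mathbb Z)$, $\lambda=y\,dz$ and $Z_\gamma=\frac1\pi\oint_\gamma\lambda$. Then $dZ$ maps $T_u\cB$ isomorphically onto the Lagrangian subspace $H^{1,0}(\Sigma_u)$ of $\Gamma_u^*\otimes\C$. We take $\langle\,,\rangle$ to be minus the intersection form. Thus $\langle a,b\rangle=-\int a\wedge b$ on cohomology, and $\langle dZ\wedge d\bar Z\rangle$ is positive. Let $T_u$ be the torus of maps $\cX:\Gamma_u\to\C^\times$ with $\cX_\gamma\cX_{\gamma'}=(-1)^{\langle\gamma,\gamma'\rangle}\cX_{\gamma+\gamma'}$. Its unitary elements $e^{i\theta}$ form the fiber $\cM'_u$ of a torus bundle $\cM'\to\cB'$. The semiflat coordinates are
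\[ \Xsf_\gamma(\zeta)=\exp\left(\pi RZ_\gamma/\zeta+i\theta_\gamma+\pi R\zeta\bar Z_\gamma\right). \]

Set $\Omega(\gamma;u)=1$ if $\gamma$ is the lift of a saddle connection of $P_u\,dz^2$, and $\Omega(\gamma;u)=0$ otherwise. In the first case $\gamma$ is a \emph{BPS class} and $\ell_\gamma=\mathbb R_-Z_\gamma$ is a \emph{BPS ray}. Near any squarefree polynomial only finitely many BPS classes occur. A phase $\vartheta$ is \emph{regular} if $e^{i\vartheta}$ lies on no BPS ray. Put
\[ \cK_\gamma\cX_{\gamma'}=\cX_{\gamma'}(1-\cX_\gamma)^{\langle\gamma',\gamma\rangle},\qquad S_\ell=\prod_{\ell_\gamma=\ell}\cK_\gamma^{\Omega(\gamma;u)} . \]
On a wall of marginal stability, $S_\ell$ means the ordered product over the rays near $\ell$ for a nearby generic polynomial. The problem of \cite{GMN1,Garza1} asks for a piecewise holomorphic map $\cX:\C^\times\to T_u$ such that
\begin{equation}\label{rh}
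\cX^+=S_\ell^{-1}\cX^-\ \text{ on each }\ell,\qquad
\overline{\cX_{-\gamma}(-1/\bar\zeta)}=\cX_\gamma(\zeta),\qquad
\xi:=\lim_{\zeta\to0}e^{-\pi RZ/\zeta}\cX(\zeta)\ \text{ exists in }T_u .
\end{equation}
Here $+$ is the counterclockwise side. The integral equation of \cite{GMN1} labels a solution by $\theta=\arg\xi$.

\subsection{The Riemann-Hilbert problem in the cluster variety}

Regard the $\nu$ directions in the $z$-plane on which $z^\nu/\zeta^2>0$ as the vertices of a polygon. Let $\cY(\zeta)$ be the space of assignments of a line in $\C^2$ to each vertex, with consecutive lines distinct, modulo $PGL_2(\C)$. These spaces form a flat bundle $\cY$ over $\C^\times$, whose monodromy shifts the vertices by two steps. The polygons of $\zeta$ and $-1/\bar\zeta$ coincide.

Since $\nu$ is odd, the lines have generators $s_j$ with $s_j\wedge s_{j+1}=\pm1$. The functions $x_{ij}=s_i\wedge s_j$ are then defined up to sign, and with a fixed choice of signs they embed $\cY(\zeta)$ in an affine space. For each triangulation of the polygon, the $x_e$ attached to its $2n$ diagonals identify the set where none of them vanishes with $(\C^\times)^{2n}$.

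These charts cover $\cY(\zeta)$. Indeed, at least three different lines occur. If one of them occurs only once, take all diagonals from its vertex. Otherwise cut off the middle one of three consecutive vertices with different lines, and use induction.

If $e=13$ is the diagonal of a quadrilateral with vertices $1,2,3,4$ in counterclockwise order, put $Y_e=x_{12}x_{34}/(x_{23}x_{41})$. The form
\begin{equation}\label{cluster}
\varpi_{\cY}=-\frac1{8\pi^2R}\sum_e d\log Y_e\wedge d\log x_e
\end{equation}
is independent of the triangulation and is holomorphic symplectic \cite{FG}. We use the following standard facts on WKB triangulations \cite{GMN2,BS,A1}.

\begin{enumerate}
\item For regular $\vartheta$, the foliation $\im(e^{-i\vartheta}\lambda)=0$ has $2n$ strips. One trajectory $e$ from each strip gives a triangulation, which is locally constant in $(\vartheta,P)$. Call its chart $\cY_\vartheta$. The lifts $c_e$ of these trajectories, oriented by $e^{-i\vartheta}\lambda>0$ and closed up at $\infty$, form a basis of $\Gamma_u$. The dual basis, with intersection numbers $\gamma_e\cdot c_{e'}=\delta_{ee'}$, consists of BPS classes.
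\item There is an isomorphism $\cX^\vartheta:\cY_\vartheta\to T_u$ with $\cX^\vartheta_{\gamma_e}=Y_e$ and $\cX^\vartheta_{c_e}=\pm x_e$. It satisfies $\cX^{\vartheta+\pi}_\gamma=\cX^\vartheta_{-\gamma}$.
\item When $\vartheta$ crosses a BPS ray $\ell$ counterclockwise, $\cX^\vartheta$ changes by $S_\ell^{-1}$.
\end{enumerate}
By the Riemann bilinear relation, \eqref{cluster} equals $\frac1{8\pi^2R}\langle d\log\cX^\vartheta\wedge d\log\cX^\vartheta\rangle$. By parallel transport we use $\cX^\vartheta$ over the whole sector $\Delta_\vartheta=\{|\arg\zeta-\vartheta|\le\pi/4\}$. Throughout, $\tau=R(|\zeta|+|\zeta|^{-1})$.

\begin{lemma}\label{trans}
Locally uniformly in the squarefree polynomial $P$, there are $c,C>0$ with the following property. Let $\zeta\in\Delta_\vartheta\cap\Delta_{\vartheta'}$ and $\tau\ge C$. A point with $\cX^\vartheta=\Xsf(\zeta)e^f$ and $|\re f|\le c\tau$ lies in $\cY_{\vartheta'}$, and there
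\[ \cX^{\vartheta'}=\Xsf(\zeta)e^{f+G(f)},\qquad |G|+|dG|\le Ce^{-c\tau}. \]
\end{lemma}
\begin{proof}
The change of chart is a composition of boundedly many $\cK_\gamma^{\pm1}$ whose rays are within $\pi/4$ of $\zeta$. For these classes $|\Xsf_\gamma(\zeta)|\le\exp(-\pi|Z_\gamma|\tau/\sqrt2)$. For small $c$, the estimate therefore holds for each factor in turn.
\end{proof}

\begin{definition}
A \emph{solution} at $(R,u)\in(0,\infty)\times\cB'$ is a holomorphic section $x$ of $\cY$ such that $x(-1/\bar\zeta)=\overline{x(\zeta)}$ and such that the limit $\xi\in T_u$ in \eqref{rh} exists for $\cX(\zeta):=\cX^{\arg\zeta}(x(\zeta))$.
\end{definition}

The functions $\cX_\gamma$ of a solution satisfy \eqref{rh}, but they may have finitely many zeros and poles. Conversely, by (3) and Morera's theorem, a $T_u$-valued solution of \eqref{rh} glues to a solution in our sense. By Lemma \ref{trans}, $e^{-\pi RZ/\zeta}\cX^\vartheta(x(\zeta))\to\xi$ as $\zeta\to0$ in all of $\Delta_\vartheta$.

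Let $\cS$ be the set of all triples $(R,u,x)$, and $\cS_R$ its slice at $R$. A sequence in $\cS$ converges if $R$ and $u$ converge, $x$ converges locally uniformly, and each function $e^{-\pi RZ_{c_e}/\zeta}\cX^\vartheta_{c_e}(x(\zeta))$ converges uniformly on $\Delta_\vartheta\cap\{|\zeta|\le1\}$, for every $\vartheta$ regular at the limit. The closed subsets of $\cS$ are the sequentially closed ones.

We call a solution \emph{small} if, with $\theta=\arg\xi$, we have $\cX=\Xsf e^f$ off the BPS rays, where $f$ is holomorphic, has a real limit at $0$, and satisfies $|f_\gamma|\le1$ for all BPS classes. The solutions obtained by iteration at large $R$ in \cite{GMN1,Garza2} are of this kind.

\subsection{Statement of Results}

The first theorem continues the small solutions to all radii.

\begin{theorem}\label{thmsol}
There is exactly one continuous family of solutions $x(R,u,\theta)$, parametrized by $(0,\infty)\times\cM'$, such that
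\begin{enumerate}
\item[(i)] $\xi\in e^{i\theta}\exp H^{1,0}(\Sigma_u)$;
\item[(ii)] for some $(u,\theta)$, the solution is small for all large $R$.
\end{enumerate}
For each $R>0$ its members form a connected component of $\cS_R$. Suppose that $R$ is large depending on $u$, or that $R$ is arbitrary and $u=(u_0,0,\dots,0)$ with $|u_0|$ large depending on $R$. Then the members over $(R,u)$ are exactly the small solutions, and $\arg\xi$ maps them bijectively onto $\cM'_u$.
\end{theorem}

We call these solutions \emph{distinguished}. Condition (i) only fixes their labels. Where the last assertion applies, it differs from the labelling $\theta=\arg\xi$ by a reparametrization of the torus. The second theorem shows that poles have to be allowed.

\begin{theorem}\label{thmpoles}
For every $R>0$ there is a neighborhood of $D$ with the following property. For each $u\in\cB'$ in it, the set of $\theta$ for which some $\cX_\gamma$ has a pole off the BPS rays is open and nonempty. Consequently, for no $R>0$ is there a continuous family of $T_u$-valued solutions of \eqref{rh} on all of $\cM'$, with $\arg\xi=\theta$, which contains a distinguished solution.
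\end{theorem}

Our main theorem is the following.

\begin{theorem}\label{thmmain}
Let $n\ge1$, $P_*$ and $R>0$ be arbitrary. Let $\cM$ be the closure of the set of pairs $(u,x(R,u,\theta))$, taken with respect to convergence of $u$ in $\cB$ and locally uniform convergence of $x$. Then $\cM$ is a smooth manifold of dimension $4n$ containing $\cM'$ as a dense open set. It is proper over $\cB$, and its fibers are the compactified Jacobians of the curves $\Sigma_u$. The forms
\[ \varpi(\zeta)=\frac1{8\pi^2R}\langle d\log\cX(\zeta)\wedge d\log\cX(\zeta)\rangle \]
extend smoothly to $\cM$, where they are the twistor family $-\frac i{2\zeta}\omega_++\omega_3-\frac{i\zeta}2\omega_-$ of a complete hyperk\"ahler metric. This metric is the $L^2$ metric \eqref{L2}.
\end{theorem}

\section{The total space and its harmonic bundles}\label{harm}

\subsection{The total space}\label{total}

Let $\cJ\to\cB$ be the relative compactified Jacobian. Its fiber $\cJ_u$ consists of the torsion-free sheaves $L$ of rank one on $\Sigma_u$ with $\chi(L)=0$. The curves are integral and have the smooth section $\infty$, so $\cJ$ is projective over $\cB$ and has a universal sheaf \cite{AK}.

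We recall the charts of Mumford and Beauville \cite{Mum,Beau}. If $H^0(L)=0$, the direct image of $L$ on $\mathbb P^1$ is $\mathcal O(-1)^2$. Multiplication by $y$ is a matrix of polynomials of degree at most $n+1$, whose top coefficient is nilpotent and nonzero. It is conjugate by constants to a unique matrix
\begin{equation}\label{mumford}
\begin{pmatrix}V&(P_u-V^2)/U\\U&-V\end{pmatrix},\qquad U\text{ monic of degree }n,\quad\deg V<n .
\end{equation}
Each pair $(U,V)$ determines a unique $u$ with $U\mid P_u-V^2$. Hence this open subset of $\cJ$ is $\C^{2n}$. If $h^0(L)>0$, then $h^0(L(q-p))=h^0(L)-1$ for general smooth points $p,q$. So translates of this chart by local families of line bundles cover $\cJ$. It follows that $\cJ$ is smooth of complex dimension $2n$, and that its part $\cJ'$ over $\cB'$ is dense.

The direct image of $L$ over $\C$ is a Higgs bundle with field $\varphi=y\,dz$. Over a small open set of $\cJ$, choose a trivialization of its determinant, algebraic in $z$, and a generator of $L$ at $\infty$, both holomorphic in $L$. Put $t=z^{-1/2}$. For large $z$, the two values of the generator above $z$ form an eigenframe of $\varphi$, whose determinant is $t^3$ times an invertible function of $t^2$. Divide by the square root of this determinant and by the constants $e^{\pm i\pi/4}$. This gives a holomorphic frame $\be_\pm$ of determinant one, with monodromy $(\be_+,\be_-)\mapsto\pm(\be_-,-\be_+)$.

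We may thus regard the family as a smooth family $(\bar\partial_L,\varphi_L)$ on a fixed $SU(2)$ bundle $E\to\C$. For large $z$ the frame $\be_\pm$ is unitary, holomorphic and independent of $L$, and
\[ \varphi_L=\lambda\sigma,\qquad\sigma=\diag(1,-1). \]
There we split a section of $\mathfrak{sl}(E)$ into diagonal and off-diagonal parts, $\eta=\eta^\parallel+\eta^\perp$. Note that $\eta^\parallel=f\sigma$ with $f$ an \emph{odd} function of $t$.

Let $w$ be the primitive of $\lambda$ near $\infty$ which is odd in $t$, and put $\rho=|w|\asymp|t|^{-\nu}$. We write $\delta$ for a derivative along $\cJ$. Since $\deg\delta P<n$, we have $\delta w=O(t)$.

\subsection{Harmonic metrics}

We consider pairs $(A,\Phi)$, with $A$ unitary and $\det\Phi=-P\,dz^2$, which solve
\begin{equation}\label{hitchin}
\bar\partial_A\Phi=0,\qquad F_A+R^2[\Phi\wedge\Phi^\dagger]=0 .
\end{equation}
The next estimates are due to Simpson \cite{S2} and Mochizuki \cite{Moc}. We recall the short proof in rank two.

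\begin{lemma}\label{decouple}
The following hold with universal constants.
\begin{enumerate}
\item[(a)] At the center of a disc of radius $r$, $|\Phi_z|^2\le C(\sup|P|+(Rr)^{-2})$, the supremum being over the disc.
\item[(b)] Use the metric $R^2|P||dz|^2$, and split $E$ into an eigenline of $\Phi$ and its orthogonal complement. At distance $d\ge1$ from the zeros of $P$, the curvature and the off-diagonal parts of $A$ and $R\Phi$ are $O(e^{-cd})$. The same is true of their covariant derivatives of any fixed order.
\end{enumerate}
\end{lemma}
\begin{proof}
The Bochner formula gives
\[ \Delta\log|\Phi_z|^2\ge cR^2\frac{|[\Phi_z,\Phi_z^\dagger]|^2}{|\Phi_z|^2}=2cR^2\left(|\Phi_z|^2-\frac{4|P|^2}{|\Phi_z|^2}\right), \]
and (a) follows from the Ahlfors lemma. For (b), use the coordinate $R\int\lambda$. In it $R\Phi$ has the matrix $\left(\begin{smallmatrix}1&b\\0&-1\end{smallmatrix}\right)$. The function $f=\log(1+|b|^2/2)$ satisfies $\Delta f\ge cf$, and by (a) it is bounded away from the zeros. The maximum principle gives $f=O(e^{-cd})$, so $b$ and $F_A$ are exponentially small. Elliptic regularity in Coulomb gauge bounds all derivatives, and by interpolation they are exponentially small too. Finally, $\bar\partial_A\Phi=0$ expresses the off-diagonal part of $A$ as a derivative of $b$.
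\end{proof}

Write $D''\eta=(\bar\partial_A\eta,[\Phi,\eta])$. Give pairs $(\alpha,\psi)\in\Omega^{0,1}\oplus\Omega^{1,0}$ with values in $\mathfrak{sl}(E)$ the norm
\begin{equation}\label{L2}
\|(\alpha,\psi)\|^2=\frac1{\pi^2R}\int_\C\left(|\alpha_{\bar z}|^2+R^2|\psi_z|^2\right)d^2z ,
\end{equation}
where $d^2z$ is Euclidean area. Let $\cV$ be the completion of the compactly supported sections in the norm $\|D''\eta\|$. It is unchanged by bounded complex gauge transformations.

\begin{lemma}\label{family}
For every $R>0$ and $L\in\cJ$, a bounded complex gauge transformation of determinant one takes $(\bar\partial_L,\varphi_L)$ to a solution $(A,\Phi)$ of \eqref{hitchin}. It is unique up to unitary gauge. Locally it can be chosen smooth in $(R,L)$, so that in the frame $\be_\pm$ and the metric $|dw|^2$
\begin{equation}\label{decay}
A-d=O(\rho^{-1-1/\nu}),\qquad \Phi-\lambda\sigma=O(\rho^{-4})\ \text{ in }C^1 .
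\end{equation}
These bounds are locally uniform and also hold for derivatives in $(R,L)$. The gauge transformation changes the first variation of the Higgs bundle by an element of $D''\cV$.
\end{lemma}
\begin{proof}
\emph{Existence.} Simpson's theorem \cite[Theorem 1]{S1} applies on $\C$ with the Fubini-Study metric. It says that an analytically stable Higgs bundle, with a Hermitian metric of bounded contracted curvature, has a mutually bounded metric with the same determinant which solves the trace-free equation. Our initial metric solves \eqref{hitchin} outside a compact set. Stability is automatic, because $P_u$ is not a square and so there is no invariant line subbundle. If $h,h'$ are two such metrics, then $\tr(h^{-1}h')$ is bounded and subharmonic on $\C$, hence constant. This forces $h^{-1}h'$ to be a parallel endomorphism commuting with $\varphi$, so $h=h'$.

\emph{Function spaces.} Fix $(R_0,L_0)$. Extend $|dw|^2$ to a metric on $\C$ and $\rho$ to a positive function, and use uniform H\"older norms for this metric. Let $\mathfrak B$ be the Banach space of traceless Hermitian $\eta\in C^{2,1/2}$ such that, near infinity,
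\[ \rho^4\eta^\perp\in C^{2,1/2},\qquad\rho^4\Delta\eta^\parallel\in C^{0,1/2}. \]
If $\eta^\parallel=f\sigma$, then $f$ is bounded and has bounded Laplacian in the coordinate $t$. So it is $C^1$ at $t=0$, and it vanishes there because it is odd. Therefore
\begin{equation}\label{diagdecay}
\eta=O(\rho^{-1/\nu}),\qquad d\eta=O(\rho^{-1-1/\nu}).
\end{equation}
Let $h$ be Simpson's metric at $(R_0,L_0)$. By Lemma \ref{decouple}(b), the quantities $h(\be_+,\be_-)$ and $\Delta\log h(\be_+,\be_+)$ decay exponentially in $\rho$ with their derivatives; the second is the curvature of an eigenline. Hence the solution is obtained by a gauge transformation $e^{\eta_0}$ with $\eta_0\in\mathfrak B$.

At this solution the K\"ahler identities make $\|D''\eta\|^2$ a fixed multiple of $\|d_A\eta\|^2+R^2\|[\Phi,\eta]\|^2+R^2\|[\Phi^\dagger,\eta]\|^2$. On large circles the commutators control $\eta^\perp$, and the angular derivative controls $\eta^\parallel$ because it is odd. Together with the Poincar\'e inequality on a disc, this gives
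\begin{equation}\label{hardy}
\int_\C\frac{|\eta|^2}{1+|z|^2}\,d^2z\le C\|D''\eta\|^2 .
\end{equation}
A cutoff argument shows that $\cV$ consists of the $\eta$ for which both sides are finite.

\emph{Smooth dependence.} Apply $e^\eta e^{\eta_0}$ to $(\bar\partial_L,\varphi_L)$ and form the left side of the second equation in \eqref{hitchin}. Near infinity this is a constant multiple of $\Delta(\eta+\eta_0)^\parallel$, plus terms with a factor from the $2$-jet of $\eta^\perp$ or $\eta_0^\perp$. So it is a smooth map of $(\eta,R,L)$ into $\rho^{-4}C^{0,1/2}$. Its derivative in $\eta$ at the given solution is a multiple of $D''^*D''$. This operator is injective on $\mathfrak B\subset\cV$ by \eqref{hardy}.

For $f\in\rho^{-4}C^{0,1/2}$, \eqref{hardy} also gives a weak solution $\eta\in\cV$ of $D''^*D''\eta=f$. It satisfies $\Delta|\eta|\ge-C|f|$. The mean value inequality on discs of radius $|z|/2$ about $z$ shows that $\eta$ is bounded, and the Schauder estimates put it in $C^{2,1/2}$. Near infinity the operator preserves the splitting, up to coefficients in $\rho^{-4}C^{0,1/2}$. Thus $\rho^4\Delta\eta^\parallel\in C^{0,1/2}$ and $\Delta|\eta^\perp|\ge c|\eta^\perp|-C\rho^{-4}$. Comparison with $C'\rho^{-4}+\epsilon\log\rho$, as $\epsilon\to0$, gives $\eta^\perp=O(\rho^{-4})$. By the Schauder estimates again, $\eta\in\mathfrak B$.

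The implicit function theorem now gives a smooth $\mathfrak B$-valued function $\eta(R,L)$. The remaining claims follow from \eqref{diagdecay}.
\end{proof}

\subsection{The tangent space}

Let $\cH_L$ be the space of $L^2$ pairs $(\alpha,\psi)$ satisfying
\[ \bar\partial_A\psi+[\alpha\wedge\Phi]=0,\qquad\partial_A\alpha+R^2[\Phi^\dagger\wedge\psi]=0 . \]
We call a pair \emph{closed} if it satisfies the first equation. The second says that it is orthogonal to $D''\cV$. The space $\cH_L$ is preserved by multiplication by $i$ and by $(\alpha,\psi)\mapsto(R\psi^\dagger,-\alpha^\dagger/R)$, so it is a quaternionic subspace of the space of $L^2$ pairs.

\begin{lemma}\label{tangent}
Orthogonal projection of $(\delta\bar\partial_A,\delta\Phi)$ is an isomorphism $T_L\cJ\to\cH_L$, for every $L\in\cJ$.
\end{lemma}
\begin{proof}
We have to identify $T_L\cJ$ with the closed $L^2$ pairs modulo $D''\cV$, and we may work in the gauge $(\bar\partial_L,\varphi_L)$. Call a closed pair \emph{standard} if near infinity $\alpha=0$ and $\psi=(Q/2y)\sigma\,dz$, with $Q$ a polynomial of degree less than $n$. By the spectral correspondence, a standard pair defines a first order deformation of $(\Sigma_u,L)$ with $\delta P=Q$. Every tangent vector arises this way.

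The deformation is trivial exactly when the pair is $D''\eta$, with $\eta=f\sigma$ near infinity and $f$ holomorphic at $t=0$. Such an $\eta$ lies in $\cV$. Conversely, let $\eta\in\cV$ have $D''\eta$ standard. Then $Q\,dz^2=\tr(\varphi[\varphi,\eta])=0$. So $\eta=f\sigma$ near infinity, where $f$ is holomorphic with finite Dirichlet integral, hence regular at $t=0$. This proves injectivity.

Now let $(\alpha,\psi)$ be a smooth closed $L^2$ pair. Near infinity solve $[\varphi,\eta^\perp]=\psi^\perp$. Closedness gives $\bar\partial\eta^\perp=\alpha^\perp$. Also solve $\bar\partial(f\sigma)=\alpha^\parallel$ on a $t$-disc, with $f$ odd and in $W^{1,2}$. A cutoff $\eta$ of $\eta^\perp+f\sigma$ lies in $\cV$. After subtracting $D''\eta$, the pair is $(0,(Q/2y)\sigma\,dz)$ near infinity, where $Q=\tr(\varphi_z\psi_z)$ is entire. Since $Q/y$ is square integrable near infinity, $Q$ is a polynomial of degree less than $n$.
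\end{proof}

\section{Solutions}\label{sol}

\subsection{Monodromy Data}\label{stokes}

Equation \eqref{hitchin} says that the connections
\[ \nabla=d_A+R\Phi/\zeta+R\zeta\Phi^\dagger \]
are flat. Put $W=R(w/\zeta+\zeta\bar w)$, so that $\re W=\tau\re(e^{-i\arg\zeta}w)$. By \eqref{decay}, $\nabla=d+\sigma\,dW+B$ near infinity, with $B=O(\rho^{-1-1/\nu})$.

We use Levinson's classical method. Consider a path, with real parameter $t$, along which $\re W\to+\infty$, $B$ is integrable, and $\re(W(t')-W(t))\ge-C_0$ for $t'\ge t$. A flat section $s=e^{-W}v$ is obtained by iterating
\begin{equation}\label{volterra}
v(t)=\begin{pmatrix}1\\0\end{pmatrix}+\int_t^\infty\begin{pmatrix}1&0\\0&e^{-2(W(t')-W(t))}\end{pmatrix}B(t')v(t')\,dt' .
\end{equation}
The series converges, and $|v-(1,0)^T|\le\exp(e^{2C_0}\|B\|_{L^1})-1$. It can be differentiated in a parameter if the derivative of the kernel is bounded and that of $B$ has an integrable bound. Wronskians are constant, so a decaying flat section is unique up to scale. If $\re W$ is nondecreasing, every flat section is $O(e^{\re W})$ by Gronwall's inequality.

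For each vertex $j$, let $r_j$ be the curve $\im(w/\zeta)=0$ going to infinity in that direction. Use the sheet on which $\re W\to+\infty$ along $r_j$, and let $\be_+$ be the frame vector of that sheet.

\begin{lemma}\label{sections}
There are flat sections $s_j$, smooth in $(R,L)$ and holomorphic in $\zeta$, such that
\[ s_j=e^{-W}(\be_++o(1)),\qquad\delta s_j=e^{-W}o(1) \]
as $z\to\infty$ in the closed region from $r_{j-1}$ to $r_{j+1}$. In particular $s_j\wedge s_{j+1}=\pm1$.
\end{lemma}
\begin{proof}
In the coordinate $w'=e^{-i\arg\zeta}w$ the region is $|\arg w'|\le\pi$. From a point with $\re w'\ge0$, move horizontally to the right. From any other point, first move vertically away from the real axis by $|w'|$, and then to the right. On these paths $\re W$ is nondecreasing, and $B$ and $\delta B$ have $L^1$ norm $O(|w'|^{-1/\nu})$. The same paths serve for nearby $L$, because $\delta W=O(\rho^{-1/\nu})$. So \eqref{volterra} gives both estimates.

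Any two of the paths are joined far out by vertical segments of bounded length, on which $\int|B|\to0$. Hence they define the same section. On one fixed horizontal half-line, the exponential in \eqref{volterra} decays exponentially in $t'-t$ for all nearby $(R,L,\zeta)$. This gives the stated dependence on parameters.
\end{proof}

The lines $\C s_j$ in the space of flat sections define a holomorphic section $x_{R,L}$ of $\cY$, for every $L\in\cJ$. The quaternionic structure of $E$ is an antilinear isometry which intertwines the connections at $\zeta$ and $-1/\bar\zeta$. It preserves decay, so $x_{R,L}(-1/\bar\zeta)=\overline{x_{R,L}(\zeta)}$.

Let $e$ be a path from vertex $i$ to vertex $j$ whose ends are the curves $r_i,r_j$, or a trajectory of phase $\vartheta$ with $\zeta\in\Delta_\vartheta$. Suppose that $x_e\neq0$. Let $H_e$ be the flat endomorphism with $H_es_j=s_j$ and $H_es_i=-s_i$. Then
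\begin{equation}\label{variation}
\delta\log x_e=\frac12\int_e\tr(H_e\,\delta\nabla).
\end{equation}
Indeed, $d(\delta s_j\wedge s_i)=-(\delta\nabla)s_j\wedge s_i=-\frac12\tr(H_e\,\delta\nabla)\,s_j\wedge s_i$. By Lemma \ref{sections}, $\delta s_j\wedge s_i$ tends to $0$ at the end $j$ and to $\delta(s_j\wedge s_i)$ at the end $i$.

\subsection{Estimates}

\begin{lemma}\label{wkb}
For $L\in\cJ'$ the section $x_{R,L}$ is a solution. The map $(0,\infty)\times\cJ'\to\cS$ is continuous, and $\xi$ is smooth in $(R,L)$. Moreover:
\begin{enumerate}
\item[(a)] $\delta\log\cX^\vartheta=\pi R\,\delta Z/\zeta+O(1)$ as $\zeta\to0$ in $\Delta_\vartheta$. If $\delta u=0$, then $\delta\log\cX^\vartheta\to\delta\log\xi$.
\item[(b)] If $P_u$ ranges over a compact set of squarefree monic polynomials, then for large $R$ all the $x_{R,L}$ are small.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a regular $\vartheta$ and a trajectory $e$ from $i$ to $j$ in one of its strips, parametrized by $dt=e^{-i\vartheta}\lambda$. Let $\zeta\in\Delta_\vartheta$ and $|\zeta|\le1$. Then $\re(dW/dt)\ge c\tau$ on $e$, and this persists on the same path for nearby polynomials.

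Choose along $e$ an eigenframe of $\Phi$ of determinant one, whose first vector has unit length. Near each end, take this vector to be the normalized projection of $\be_+$. In this frame
\[ \nabla=d+\sigma\,dW+B_0+\zeta B_1, \]
where $B_0$ is the matrix of $A$ and $B_1=R(\Phi^\dagger-\bar\lambda\sigma)$. Both are bounded and integrable by \eqref{decay}. So \eqref{volterra} applies on the whole of $e$, with $v$ uniformly bounded. The primitives $w$ normalized at the two ends differ by $\pi Z_{c_e}$. Evaluating the Wronskian as $t\to-\infty$ therefore gives
\begin{equation}\label{wronskian}
x_e=\pm\exp\left(\pi RZ_{c_e}/\zeta+\pi R\zeta\bar Z_{c_e}\right)v_1(-\infty).
\end{equation}
The second row of \eqref{volterra}, and then the first, give
\begin{equation}\label{limit}
v_2(t)=O(\zeta),\qquad v_1(t)=\exp\int_t^\infty(B_0)_{11}+O(\zeta).
\end{equation}
This is uniform in $t$ and locally uniform in $(R,L)$. Hence $e^{-\pi RZ_{c_e}/\zeta}x_e$ converges, locally uniformly in $(R,L)$, to a smooth nonzero limit. By Lemma \ref{trans}, different phases give the same $\xi\in T_u$. This proves the first assertions.

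By \eqref{limit} and its analogue for $s_i$, we have $H_e=\sigma+O(\zeta)$ uniformly on $e$. The forms $\delta A$ and $\delta\Phi$ are integrable on $e$, and $\frac12\tr(\sigma\,\delta\Phi)=\delta\lambda$. So \eqref{variation} gives the first part of (a). If $\delta u=0$, the kernel in \eqref{volterra} does not vary. The differentiated equation then shows that \eqref{limit} may be differentiated, with the same errors. This gives the second part.

For (b), note that the $|\lambda|$-distance from the point $t$ of $e$ to the zeros is at least $c(1+|t|)$. By Lemma \ref{decouple}(b), $B_0+\zeta B_1$ is the sum of a term $ia\sigma$, with $a$ real, integrable and independent of $\zeta$, and a term of $L^1$ norm $O(e^{-cR})$. Absorbing $i\int a$ into $W$ does not change $\re W$. Thus $v_1(-\infty)$ is a constant of modulus one times $1+O(e^{-cR})$. By \eqref{wronskian}, with $\theta=\arg\xi$,
\[ \cX^\vartheta=\Xsf\exp O(e^{-cR})\qquad\text{on }\Delta_\vartheta\cap\{|\zeta|\le1\}. \]
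Reality, applied to the phase $\vartheta+\pi$, gives the same for $|\zeta|\ge1$. Finitely many sectors cover $\C^\times$, so Lemma \ref{trans} proves (b).
\end{proof}

\begin{lemma}\label{inject}
If $L,L'\in\cJ_u$ and $x_{R,L}(1)=x_{R,L'}(1)$, then $L=L'$. Here $u\in D$ is allowed.
\end{lemma}
\begin{proof}
At $\zeta=1$ there is a flat isomorphism $k$ of determinant one which takes each $s_j$ to a multiple of $s'_j$. Lemma \ref{sections}, applied to the frames $(s_j,s_{j+1})$, shows that $k$ is bounded. Write the connection on the bundle of homomorphisms as $d_A+\Theta$, with $\Theta$ self-adjoint. Since $d_A^*\Theta=0$, we get $\Delta|k|^2=4|\Theta k|^2$. A bounded subharmonic function on $\C$ is constant, so $\Theta k=0$ and $d_Ak=0$. Thus $k$ is an isomorphism of Higgs bundles, that is, an isomorphism $L\to L'$ away from $\infty$. The generators of both sheaves at $\infty$ have norm comparable to $|z|^{-3/4}$. As $k$ and $k^{-1}$ are bounded, the isomorphism extends over $\infty$.
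\end{proof}

\section{Extension of the metric to the singular fibers}\label{metric}

Fix $R$, and let $\varpi(\zeta)$ be the pullback of $\varpi_\cY$ under $L\mapsto x_{R,L}(\zeta)$. It is a smooth closed form on all of $\cJ$. Wherever the coordinates $\cX_\gamma$ are defined, it is given by the formula of Theorem \ref{thmmain}. The next lemma is a version of the computations of Goldman \cite{Gol} and Boalch \cite{Boa}.

\begin{lemma}\label{goldman}
For tangent vectors $\delta,\delta'$ at any point of $\cJ$,
\[ \varpi(\zeta)(\delta,\delta')=-\frac1{4\pi^2R}\int_\C\tr(\delta\nabla\wedge\delta'\nabla). \]
\end{lemma}
\begin{proof}
Choose a triangulation whose chart contains $x_{R,L}(\zeta)$. Draw it on a large compact polygon with vertices on the curves $r_j$, and prolong every edge to infinity along these curves. The plane is cut into triangles and $\nu$ outer sectors. On each face $F$ we choose a traceless primitive $\eta_F$, with $\nabla\eta_F=\delta\nabla$.

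For any primitive $\eta$, the sections $\delta s_j+\eta s_j$ are flat. The three lines of a triangle are distinct, so there is a unique $\eta_F$ with
\[ \delta s_j+\eta_Fs_j=\mu_{F,j}s_j,\qquad\mu_{F,j}\in\C, \]
at its three vertices. For each side $ij$ we then have $\delta\log x_{ij}=\mu_{F,i}+\mu_{F,j}$. On the sector between $r_j$ and $r_{j+1}$, put $\Psi=(s_j,s_{j+1})$ and $\eta_F=-\delta\Psi\,\Psi^{-1}$. This satisfies the same relation with $\mu=0$, and it tends to zero at infinity by Lemma \ref{sections}. Also $\delta'\nabla=O(|z|^{-3/2})|dz|$. Stokes' theorem therefore gives
\[ \int_\C\tr(\delta\nabla\wedge\delta'\nabla)=\sum_e\int_e\tr\big((\eta_{\rm left}-\eta_{\rm right})\,\delta'\nabla\big). \]
Here the sum is over the prolonged edges. The prolongations cancel in pairs in the boundary of each triangle.

The difference $\eta_{\rm left}-\eta_{\rm right}$ is flat and preserves the two lines of $e$, so it equals $\kappa_eH_e$ for a constant $\kappa_e$. By \eqref{variation}, $e$ contributes $2\kappa_e\,\delta'\log x_e$. This vanishes for a side of the polygon. For a diagonal oriented from $3$ to $1$, the triangle $123$ is on the left, and
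\[ \delta\log Y_e=(\mu_{{\rm left},1}-\mu_{{\rm right},1})-(\mu_{{\rm left},3}-\mu_{{\rm right},3})=2\kappa_e . \]
The integral is thus $\sum_e\delta\log Y_e\;\delta'\log x_e$. It is skew in $\delta,\delta'$, and comparison with \eqref{cluster} proves the lemma.
\end{proof}

\begin{theorem}\label{hk}
The forms $\varpi(\zeta)$ are the twistor family of a complete hyperk\"ahler metric $g$ on $\cJ$, given by \eqref{L2} on $\cH_L$. For each $\zeta\in\C^\times$, the map $L\mapsto x_{R,L}(\zeta)$ is a local diffeomorphism.
\end{theorem}
\begin{proof}
Write $(\delta\bar\partial_A,\delta\Phi)=(\alpha,\psi)+D''\eta$ with $(\alpha,\psi)\in\cH_L$ and $\eta\in\cV$. The left side, the pair $(\alpha,\psi)$ and all unitary gauge variations solve the linearization of \eqref{hitchin}. So the Hermitian part of $\eta$ is killed by $D''^*D''$, and it vanishes. Hence
\[ \delta\nabla=a_\zeta+\nabla\eta,\qquad a_\zeta=\alpha-\alpha^\dagger+R\psi/\zeta+R\zeta\psi^\dagger . \]
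Compactly supported sections are dense in $\cV$, so $\nabla\eta$ pairs to zero with every $\nabla$-closed $L^2$ form. Lemma \ref{goldman} becomes
\[ \varpi(\zeta)(\delta,\delta')=-\frac1{4\pi^2R}\int_\C\tr(a_\zeta\wedge a'_\zeta). \]
The right side is the twistor family of the flat hyperk\"ahler structure \eqref{L2} on pairs. In particular, its constant term at $(\alpha',\psi')=i(\alpha,\psi)$ is \eqref{L2}. By Lemma \ref{tangent}, $T_L\cJ$ is a quaternionic subspace of the space of pairs. So $\cJ$ has an almost hyper-Hermitian structure whose three fundamental forms are smooth and closed. Such a structure is hyperk\"ahler \cite[Lemma 6.8]{Hit}. Since $\re\varpi(\zeta)$ is nondegenerate, $L\mapsto x_{R,L}(\zeta)$ is an immersion between manifolds of equal dimension.

For completeness, put $r(u)=\max_k\{1,|u_k|^{1/(N-k)}\}$. This is a proper function on $\cJ$. Lemma \ref{decouple}(a) gives $|\Phi_z|^2\le Cr^N$ on $|z|\le r$, with $C$ independent of $L$. Since $\delta P=\tr(\Phi_z\psi_z)$,
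\[ g(\delta,\delta)\ge cr^{-N}\int_{|z|\le r}|\delta P|^2\,d^2z\ge c'\sum_k r^{2k+2-N}|\delta u_k|^2\ge c'\sum_k r^{-2(N-k)}|\delta u_k|^2 . \]
Thus $\log r$ is Lipschitz for $g$, and closed bounded sets are compact.
\end{proof}

\section{Uniqueness}\label{uniq}

Near a given polynomial, fix finitely many regular phases $\vartheta_a$ such that the interiors of the sectors $\Delta_a=\Delta_{\vartheta_a}$ cover $\C^\times$. Write $\cX^a=\cX^{\vartheta_a}$. Let $\chi_a(\arg\zeta)$ be a subordinate partition of unity. If the $f_a$ are holomorphic on the $\Delta_a$, then $f=\sum\chi_af_a$ satisfies
\begin{equation}\label{dbar}
|\bar\partial f|\le C|\zeta|^{-1}\max_{a,b}|f_a-f_b| ,
\end{equation}
the maximum being over the sectors containing $\zeta$. Suppose that on $0<|\zeta|\le\epsilon$ the $f_a$ are bounded and $|f_a-f_b|\le K|\zeta|$. Subtract from $f$ the Cauchy transform of $\bar\partial f$ and apply the maximum principle. The result is
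\begin{equation}\label{maxpr}
\max_a\sup_{|\zeta|\le\epsilon}|f_a|\le\max_a\sup_{|\zeta|=\epsilon}|f_a|+C\epsilon K .
\end{equation}

\subsection{Nearby solutions}

\begin{theorem}\label{component}
The solutions $x_{R,L}$, with $R>0$ and $L\in\cJ'$, form an open and closed subset of $\cS$.
\end{theorem}
\begin{proof}
The set is closed because $\cJ\to\cB$ is proper. To prove that it is open, let $(R_k,u_k,x_k)$ converge to $(R,u,x)$, where $x=x_{R,L}$. By Theorem \ref{hk} and the implicit function theorem, there are $L_k\to L$, lying over points $u'_k$, such that $x'_k=x_{R_k,L_k}$ agrees with $x_k$ at $\zeta=1$. By reality they also agree at $\zeta=-1$. We show that $(u_k,x_k)=(u_k',x'_k)$ for large $k$.

\emph{Step 1: control near $\zeta=0$.} Both sequences converge to $x$ in $\cS$. So for small fixed $\epsilon$ and large $k$ we can write, on $\Delta_a\cap\{|\zeta|\le\epsilon\}$,
\[ d_a:=\log\frac{\cX^a(x_k)}{\cX^a(x'_k)}=\frac{\pi R_k(Z(u_k)-Z(u'_k))}\zeta+f_a , \]
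where $f_a\to0$ uniformly as $k\to\infty$. Put
\[ M_k=|u_k-u'_k|+\max_a\sup_{|\zeta|\le\epsilon}|f_a|,\qquad m_k=\max_a\sup_{|\zeta|=\epsilon}|d_a| . \]
The segment joining the logarithmic coordinates of the two points lies in the region of Lemma \ref{trans}. On overlaps we therefore have
\[ |f_a-f_b|=|d_a-d_b|\le Ce^{-c/|\zeta|}M_k/|\zeta|\le C'M_k|\zeta| , \]
with $C'$ independent of $\epsilon$ and $k$. Apply \eqref{maxpr} to the functions $\zeta d_a$ and let $\zeta\to0$. This gives $|Z(u_k)-Z(u'_k)|\le C(\epsilon m_k+\epsilon^2M_k)$. Since $Z$ is an immersion, $|u_k-u'_k|$ obeys a bound of the same form. Now apply \eqref{maxpr} to the $f_a$. We obtain $M_k\le Cm_k+C\epsilon M_k$. With $\epsilon$ fixed small enough,
\begin{equation}\label{apriori}
M_k\le Cm_k .
\end{equation}
In particular $x_k=x'_k$ implies $u_k=u'_k$.

\emph{Step 2: linearization.} Suppose that $x_k\ne x'_k$ along a subsequence. Pass to the $\nu$-fold cover of $\C^\times$ and use the affine embedding of $\cY$. Divide $x_k-x'_k$ by its supremum on $\epsilon\le|\zeta|\le1/\epsilon$. This supremum is positive and at least $cm_k$. By \eqref{apriori} and reality, the quotients are locally uniformly bounded. By Montel's theorem a subsequence converges to a nonzero holomorphic vector field $\dot x(\zeta)\in T_{x(\zeta)}\cY(\zeta)$. It satisfies the linearized reality condition and vanishes at $\pm1$. By \eqref{apriori}, after passing to a further subsequence,
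\[ d\log\cX^a(\dot x)=\pi R\,dZ(\dot u)/\zeta+O(1)\qquad(\zeta\to0) \]
for some $\dot u\in T_u\cB$.

\emph{Step 3: three zeros.} Each $v\in T_L\cJ\otimes_{\mathbb R}\C$ gives, by complex linear extension of the differential, a holomorphic vector field $v(\zeta)$ along $x$. By Lemma \ref{wkb}(a) it has an expansion of the same form, with leading coefficient in $H^{1,0}(\Sigma_u)$. This subspace is Lagrangian. Hence the holomorphic function
\[ p_v(\zeta)=\varpi_\cY(\dot x(\zeta),v(\zeta)),\qquad\zeta\in\C^\times, \]
is $O(1/\zeta)$ at $0$. By reality, applied to the real and imaginary parts of $v$, it is $O(\zeta)$ at $\infty$. So $\zeta p_v$ is a polynomial of degree at most two. If $v(i)=0$, it vanishes at $1,-1,i$, and so $p_v=0$.

The kernel of $v\mapsto v(\zeta)$ is the kernel of $\varpi(\zeta)$. By Theorem \ref{hk}, this is the $(0,1)$ tangent space of the complex structure labelled by $\zeta$. On a hyperk\"ahler manifold these spaces are complementary for different $\zeta$. Thus for $\zeta\ne i$, the vectors $v(\zeta)$ with $v(i)=0$ fill $T_{x(\zeta)}\cY(\zeta)$. It follows that $\dot x=0$, a contradiction.
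\end{proof}

\subsection{Small solutions and the torus coordinates}

\begin{lemma}\label{smalluniq}
Let $P_u$ range over a compact set of squarefree monic polynomials. For large $R$, the small solutions are exactly the $x_{R,L}$, and $\arg\xi:\cJ_u\to\cM'_u$ is a homeomorphism.
\end{lemma}
\begin{proof}
Take two small solutions $x,x'$ with the same $\arg\xi$. By Lemma \ref{trans}, the functions $f_a=\log(\cX^a(x)/\cX^a(x'))$ are holomorphic and bounded on the whole sectors $\Delta_a$. If $M=\max_a\sup|f_a|$, the same lemma gives $|f_a-f_b|\le CMe^{-c\tau}$. By \eqref{dbar}, the Cauchy transform of $\bar\partial f$ is $O(Me^{-cR})$. Liouville's theorem now gives $f_a=\kappa+O(Me^{-cR})$ for a constant $\kappa$.

The limit of $f_a$ at $0$ is $\log|\xi/\xi'|$. By reality and smallness, its limit at $\infty$ is the negative of this. So $\kappa=O(Me^{-cR})$ and $M\le CMe^{-cR}$. For large $R$ this forces $M=0$.

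By Lemmas \ref{wkb}(b) and \ref{inject}, $\arg\xi$ is therefore a continuous injection $\cJ_u\to\cM'_u$. Both spaces are tori of dimension $2n$, so by invariance of domain it is a homeomorphism. Any small solution shares its value of $\arg\xi$ with some $x_{R,L}$, and hence equals it.
\end{proof}

Since $\xi$ is continuous in $R$, it follows that
\begin{equation}\label{homotopy}
\xi:\cJ_u\to T_u\ \text{ is a homotopy equivalence for all }R>0\text{ and }u\in\cB'.
\end{equation}
We have $H^1(\Sigma_u,\C)=H^{1,0}\oplus iH^1(\Sigma_u,\mathbb R)$. So every solution determines a unique $\theta\in\cM'_u$ with $\xi\in e^{i\theta}\exp H^{1,0}$.

\begin{lemma}\label{angles}
For every $R>0$, the map $L\mapsto(u,\theta)$ is a diffeomorphism $\cJ'\to\cM'$, depending smoothly on $R$.
\end{lemma}
\begin{proof}
Suppose that $\delta u=0$ and $\delta\theta=0$. Then $\delta\log\xi\in H^{1,0}$. For any $\delta'$, Lemma \ref{wkb}(a) gives
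\[ -\frac i2\omega_+(\delta,\delta')=\lim_{\zeta\to0}\zeta\,\varpi(\zeta)(\delta,\delta')=\frac1{4\pi}\langle\delta\log\xi,\delta'Z\rangle=0 . \]
Since $\omega_+$ is nondegenerate, $\delta=0$. So the map is a local diffeomorphism, and on each fiber it is a covering. By \eqref{homotopy} the covering has one sheet.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmsol}]
Define $x(R,u,\theta)=x_{R,L}$ using Lemma \ref{angles}. By Lemma \ref{wkb}, this family is continuous and satisfies (i) and (ii). As $\cM'$ is connected, Theorem \ref{component} shows that it gives a component of each $\cS_R$. Any other family satisfying (ii) meets ours, by Lemma \ref{smalluniq}. It then consists of solutions $x_{R,L}$ by Theorem \ref{component}, and (i) determines $L$.

The last assertion for large $R$ is Lemma \ref{smalluniq}. For fixed $R$, rescale $z$ by $r=|u_0|^{1/N}$. This identifies the problem for $(P_u,R)$ with the problem for $(r^{-N}P_u(rz),r^{\nu/2}R)$, and likewise the harmonic bundles. As $r\to\infty$, the new polynomial approaches the compact set $\{z^N+e^{i\phi}\}$ of squarefree polynomials. So the same lemma applies.
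\end{proof}

\begin{proof}[Proof of Theorem \ref{thmmain}]
The map $L\mapsto(u,x_{R,L})$ is continuous on $\cJ$ by Lemma \ref{sections}, and injective by Lemma \ref{inject}. Since $\cJ$ is proper over $\cB$, it is a homeomorphism onto a closed set. Since $\cJ'$ is dense, this set is $\cM$. Lemma \ref{angles} and Theorem \ref{hk} give the remaining statements.
\end{proof}

\section{Poles near the singular fibers}\label{poles}

A vanishing cycle is nontrivial in a smooth fiber, so $\xi$ winds along it. But the cycle is contractible near the singular point. We show that these two facts force a pole. Fix $R>0$ and $u^0\in D$, and let $q^0$ be a multiple root of $P_{u^0}$.

In the chart \eqref{mumford}, suppose that $U$ has distinct roots $q_1,\dots,q_n$, and put $p_i=V(q_i)$. The points $(q_i,p_i)$ lie on $\Sigma_u$ and are local coordinates on $\cJ$. On a smooth fiber, $L$ is their image under the Abel map, up to sign and translation \cite{Mum}. Let $\mathcal C\subset\cJ_{u^0}$ be the set where $(q_1,p_1)=(q^0,0)$ and the other points are smooth points of $\Sigma_{u^0}$. It is a nonempty complex manifold of dimension $n-1$.

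\begin{lemma}\label{generic}
There is $L^0\in\mathcal C$ such that no function $x_{ij}(x_{R,L^0}(\zeta))$ with $i\ne j$ vanishes identically in $\zeta$.
\end{lemma}
\begin{proof}
Suppose that $x_{ij}$ vanishes identically at $L$. Continuation around $\zeta=0$ shifts both indices by $2$, and $\nu$ is odd. So $x_{i+k,j+k}=0$ for all $k$. The configuration $x_{R,L}(1)$ is then periodic, with period a proper divisor $d$ of $\nu$. Consecutive lines are distinct, so $d\ne1$. This settles the case of prime $\nu$, including the Pentagon.

In general, the configurations of period $d\geq3$ form a subvariety of complex dimension
\[ d-3\le\nu/3-3<n-1 . \]
By Theorem \ref{hk}, the map $L\mapsto x_{R,L}(1)$ immerses $\mathcal C$. Its image cannot lie in the finite union of these subvarieties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmpoles}]
By Lemma \ref{generic}, there are an arc $I$ of the unit circle and a contractible neighborhood $O$ of $L^0$ in $\cJ$ such that no $x_{ij}$ vanishes on $O\times I$. Let $u\in\cB'$ be close to $u^0$. At least two roots of $P_u$ are close to $q^0$. Let $(q_1,p_1)$ run over the lift of a small loop around exactly two of them, and keep the other $(q_i,p_i)\in\Sigma_u$ fixed near their values at $L^0$. This gives a loop $\beta$ in $O\cap\cJ_u$. The lifted loop is nonzero in $H_1(\Sigma_u)$, and the Abel map is an isomorphism on $H_1$. By \eqref{homotopy}, $\xi\circ\beta$ is not contractible in $T_u$.

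Choose a phase $\vartheta$, regular for $u$, with $e^{i\vartheta}\in I$. Suppose that $x_{R,L}(\zeta)\in\cY_\vartheta$ for all $L$ on $\beta$ and all $\zeta=re^{i\vartheta}$ with $0<r\le1$. Then
\[ (r,L)\longmapsto e^{-\pi RZ(u)/\zeta}\,\cX^\vartheta(x_{R,L}(\zeta)) \]
is a homotopy in $T_u$ from $\xi\circ\beta$ to the loop at $r=1$. With the chart $\cX^\vartheta$ and the factor $e^{-\pi RZ(u)/\zeta}$ held fixed, the map at $r=1$ extends to all of $O$. So the loop at $r=1$ is contractible, a contradiction.

Hence some $\cX_{c_e}$ vanishes at a point of the ray of phase $\vartheta$, for some $L\in\cJ_u$. It is not identically zero, because of its asymptotics at $\zeta=0$. So $\cX_{-c_e}$ has a pole there. Any pole off the BPS rays comes from a zero of some $x_e$, and by Hurwitz's theorem it persists for nearby $L$. This proves the first assertion.

Finally, suppose that a family as in the second assertion exists. By Theorem \ref{thmsol} all its members are distinguished. It therefore defines a continuous injection $\cM'_u\to\cJ_u$ for each $u\in\cB'$, which is onto by invariance of domain. Then no distinguished solution at radius $R$ has a pole, contrary to the first assertion.
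\end{proof}

\begin{thebibliography}{99}

\bibitem{A1} D. G. L. Allegretti, \emph{Stability conditions and cluster varieties from quivers of type $A$}, Adv. Math. \textbf{337} (2018).

\bibitem{A2} D. G. L. Allegretti, \emph{Stability conditions, cluster varieties, and Riemann-Hilbert problems from surfaces}, Adv. Math. \textbf{380} (2021).

\bibitem{AK} A. Altman and S. Kleiman, \emph{Compactifying the Picard scheme}, Adv. Math. \textbf{35} (1980); part II, Amer. J. Math. \textbf{101} (1979).

\bibitem{Beau} A. Beauville, \emph{Jacobiennes des courbes spectrales et syst\`emes hamiltoniens compl\`etement int\'egrables}, Acta Math. \textbf{164} (1990).

\bibitem{BB} O. Biquard and P. Boalch, \emph{Wild non-abelian Hodge theory on curves}, Compos. Math. \textbf{140} (2004).

\bibitem{Boa} P. Boalch, \emph{Symplectic manifolds and isomonodromic deformations}, Adv. Math. \textbf{163} (2001).

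\bibitem{BM} T. Bridgeland and D. Masoero, \emph{On the monodromy of the deformed cubic oscillator}, Math. Ann. \textbf{385} (2023).

\bibitem{BS} T. Bridgeland and I. Smith, \emph{Quadratic differentials as stability conditions}, Publ. Math. IH\'ES \textbf{121} (2015).

\bibitem{FG} V. Fock and A. Goncharov, \emph{Moduli spaces of local systems and higher Teichm\"uller theory}, Publ. Math. IH\'ES \textbf{103} (2006).

\bibitem{FN} L. Fredrickson and A. Neitzke, \emph{From $S^1$-fixed points to $\mathcal W$-algebra representations}, arXiv:1709.06142.

\bibitem{FZ} L. Fredrickson and M. Zimet, \emph{Hyper-K\"ahler manifolds from Riemann-Hilbert problems I: Ooguri-Vafa-like model geometries}, arXiv:2501.01675.

\bibitem{GMN1} D. Gaiotto, G. W. Moore and A. Neitzke, \emph{Four-dimensional wall-crossing via three-dimensional field theory}, Comm. Math. Phys. \textbf{299} (2010).

\bibitem{GMN2} D. Gaiotto, G. W. Moore and A. Neitzke, \emph{Wall-crossing, Hitchin systems, and the WKB approximation}, Adv. Math. \textbf{234} (2013).

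\bibitem{Garza1} C. Garza, \emph{A construction of hyperk\"ahler metrics through Riemann-Hilbert problems I}, arXiv:1701.08188.

\bibitem{Garza2} C. Garza, \emph{A construction of hyperk\"ahler metrics through Riemann-Hilbert problems II}, arXiv:1701.08192.

\bibitem{Gol} W. Goldman, \emph{Invariant functions on Lie groups and Hamiltonian flows of surface group representations}, Invent. Math. \textbf{85} (1986).

\bibitem{HH} L. Heller and S. Heller, \emph{Higher solutions of Hitchin's self-duality equations}, arXiv:1801.02402.

\bibitem{Hit} N. Hitchin, \emph{The self-duality equations on a Riemann surface}, Proc. London Math. Soc. \textbf{55} (1987).

\bibitem{HKLR} N. Hitchin, A. Karlhede, U. Lindstr\"om and M. Ro\v cek, \emph{Hyperk\"ahler metrics and supersymmetry}, Comm. Math. Phys. \textbf{108} (1987).

\bibitem{Moc} T. Mochizuki, \emph{Asymptotic behaviour of certain families of harmonic bundles on Riemann surfaces}, J. Topol. \textbf{9} (2016).

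\bibitem{MKN} \emph{A moment map for the twisted wild moduli spaces $\mathcal M_{K,N}$}, preprint, arXiv:2612.26222.

\bibitem{Mum} D. Mumford, \emph{Tata Lectures on Theta II}, Birkh\"auser, 1984.

\bibitem{Notes} A. Neitzke, \emph{Notes on a new construction of hyperk\"ahler metrics}, arXiv:1308.2198.

\bibitem{S1} C. Simpson, \emph{Constructing variations of Hodge structure using Yang-Mills theory and applications to uniformization}, J. Amer. Math. Soc. \textbf{1} (1988).

\bibitem{S2} C. Simpson, \emph{Harmonic bundles on noncompact curves}, J. Amer. Math. Soc. \textbf{3} (1990).

\bibitem{S3} C. Simpson, \emph{The Hodge filtration on nonabelian cohomology}, Proc. Sympos. Pure Math. \textbf{62}, Part 2 (1997).

\end{thebibliography}

\end{document}
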